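\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rico}{\mathrm{Ric}^{\circ}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\vphi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Smooth tangent cones under Ricci bounds]{Uniqueness of smooth tangent cones and a neck theorem for manifolds with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

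\begin{document}

\begin{abstract}
We prove that if a noncollapsed limit of manifolds with bounded Ricci curvature has, at some point, one tangent cone with smooth cross-section, then that cone is the only tangent cone and is a bi-Lipschitz model for the space. Colding and Minicozzi proved uniqueness for limits of Einstein manifolds. We also show that noncollapsed ends with quadratic curvature decay are asymptotically conical when $|\Ric|={\rm O}(r^{-2}(\log r)^{-p})$ for some $p>1$, and that this fails for $p=1$. Both results follow from a neck theorem for arbitrary smooth Ricci-flat cones, which we prove by inverse mean curvature flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $(Z,d,x)$ be a {\bf noncollapsed limit with bounded Ricci curvature}, that is, a pointed Gromov--Hausdorff limit of complete $n$-manifolds $(M_i,g_i,x_i)$ with
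\begin{equation}\label{bounded}
|\Ric_{g_i}|\le n-1\,,\qquad \Vol(B_1(x_i))\ge v>0\,.
\end{equation}
Throughout, $n\ge4$ and $m=n-1$. By Cheeger and Colding \cite{CC96,CC97}, each tangent cone of $Z$ at $x$ is a metric cone $C(Y)$; its vertex will be denoted by $o$. A basic problem is to decide whether $C(Y)$ depends on the sequence of scales used to produce it. The same problem arises at infinity for open manifolds.

If only the lower Ricci bound is kept, tangent cones need not be unique, even when all their cross-sections are smooth \cite{Per97,CC97,CN13}. Under \eqref{bounded}, a smooth cross-section $(Y,h)$ satisfies
\begin{equation}\label{link}
\Ric_h=(m-1)\,h\,.
\end{equation}
Solutions of \eqref{link} may come in continuous families, so one must exclude a slow drift of the cross-section as the scale changes. Cheeger and Tian \cite{CT94} did so for Ricci-flat manifolds with Euclidean volume growth and quadratic curvature decay, under an integrability assumption on the cone. Colding and Minicozzi \cite{CM14} removed integrability. They proved that one smooth cross-section implies uniqueness, both at infinity for complete Ricci-flat manifolds with Euclidean volume growth, and locally for noncollapsed limits of {\it Einstein} manifolds.

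Less is known under \eqref{bounded} alone. The singular set has codimension at least four \cite{CN15}, and the tangent cone is unique, and flat, at $\mathcal H^{n-4}$-almost every singular point \cite{JN21}. Tangent cones which split a line are treated in dimension five in \cite{HO25}. For K\"ahler limits there are methods from complex geometry which also reach singular cross-sections; see \cite{DS17} and the recent preprint \cite{Kah26}. To our knowledge, it has remained open whether the theorem of Colding and Minicozzi holds for general Riemannian metrics satisfying \eqref{bounded}.

We show that it does (Theorem \ref{thm local}). At infinity we find, on the logarithmic scale, the exact decay of the Ricci tensor which forces uniqueness (Theorem \ref{thm ends}). Singular cross-sections are not considered in this paper.

Two difficulties have to be met. A Ricci bound controls only two derivatives of the metric, while the argument in \cite{CM14} uses higher order estimates supplied by the Einstein equation. Moreover, the monotone quantity in \cite{CM14} is built from a global Green function, while on an end we know nothing about the region it encloses. We therefore prove a {\bf neck theorem} (Theorem \ref{thm neck}) whose assumptions concern only an annulus. In its proof we regularize the metric, at a cost proportional to its Ricci curvature, and then foliate the annulus by inverse mean curvature flow. The total scalar curvature of the rescaled leaves, after a quadratic correction, is monotone up to an error which is {\it quadratic} in the ambient Ricci tensor. This is what leads to the sharp threshold.

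The three theorems are stated in sections \ref{sub local}, \ref{sub ends} and \ref{sub neck}, and section \ref{sub org} describes the rest of the paper.

\subsection{Tangent cones under bounded Ricci curvature}\label{sub local}
We denote by $\Theta=\lim_{r\to0^+}r^{-n}\mathcal H^n(B_r(x))$ the density of $Z$ at $x$.

\begin{theorem}[Uniqueness of smooth tangent cones]\label{thm local}
Let $(Z,d,x)$ be the limit of a sequence satisfying \eqref{bounded}. Assume that one tangent cone of $Z$ at $x$ is the cone $C(Y)$ over a smooth closed Riemannian manifold $(Y,h)$. Then:

\noindent{\bf (i):} $C(Y)$ is the only tangent cone of $Z$ at $x$;

\noindent{\bf (ii):} for every $\e>0$ there are $\varrho>0$ and a $(1+\e)$-bi-Lipschitz map of $B_\varrho(o)\subset C(Y)$ onto a neighborhood of $x$, taking $o$ to $x$;

\noindent{\bf (iii):} if $\lambda_i\to0^+$ and $(M_i,\lambda_i^{-2}g_i,x_i)\to(Z',x')$, where $R^{-n}\mathcal H^n(B_R(x'))\to\Theta$ as $R\to\infty$, then $C(Y)$ is the only tangent cone of $Z'$ at infinity.
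\end{theorem}

\subsection{Asymptotically conical ends}\label{sub ends}
On a complete manifold we let $r$ be the distance from a fixed point.

\begin{theorem}[Sharp Ricci decay for conical ends]\label{thm ends}
Let $(M,g)$ be a complete, connected, noncompact $n$-manifold such that, outside a compact set,
\begin{gather}
\label{quadratic}
|\Rm|\le K\,r^{-2}\,,\qquad \Vol\big(B_{r(y)/2}(y)\big)\ge r(y)^n/K\,,\\
\label{logdecay}
|\Ric|\le K\,r^{-2}\,(\log r)^{-p}\,.
\end{gather}

\noindent{\bf (i):} If $p>1$, then there are a smooth closed, possibly disconnected, solution $(Y,h)$ of \eqref{link}, and a diffeomorphism $X$ from $(R,\infty)\times Y$ onto the complement of a compact subset of $M$, such that, with $g_C=d\varrho^2+\varrho^2h$,
\[
|X^*g-g_C|_{g_C}\le C\,(\log\varrho)^{-\beta}\,,\qquad\beta=\beta(n,K,p)>0\,.
\]
In particular, $M$ has a unique tangent cone at infinity.

\noindent{\bf (ii):} For every $n\ge5$ there is such a manifold, with $p=1$, whose tangent cone at infinity is not unique.
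\end{theorem}

\begin{remark}[Ricci-flat ends]
No sign is imposed on $\Ric$, and nothing is assumed on compact sets. By doubling, Theorem \ref{thm ends}-(i) thus applies to Ricci-flat ends with compact boundary which satisfy \eqref{quadratic}, whether or not they have a Ricci-flat filling. For faster than quadratic curvature decay see Bando, Kasue and Nakajima \cite{BKN89}. For the decay rates of Ricci-flat ends which are already known to approach a cone polynomially, see \cite{KS22}.
\end{remark}

\subsection{The neck theorem}\label{sub neck}
Given $\Lambda\ge1$, let $\E_\Lambda$ be the class of closed connected $m$-manifolds $(Y,h)$ which satisfy \eqref{link}, $|\Rm_h|\le\Lambda$ and $\Vol(Y,h)\ge1/\Lambda$. It is compact in the smooth Cheeger--Gromov topology. We write the cone metric in the logarithmic variable, as
\[
g_h=e^{2t}(dt^2+h)\qquad\mbox{on $\R\times Y$}\,.
\]
Let $(M,g)$ be a smooth, possibly incomplete, Riemannian $n$-manifold, and let $\tau:M\to\R$ be continuous; $\tau$ plays the role of $\log r$. A {\bf $\de$-chart at scale $s$ with link $(Y,h)$} is a smooth embedding $\vphi:[-1/\de,1/\de]\times Y\to M$ such that
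\begin{gather}
\label{chart1}
\{|\tau-s|\le\de^{-1}-1\}\subset{\rm Im}\,\vphi\,,\\
\label{chart2}
|\tau\circ\vphi-s-t|\le\de\,,\qquad\big\|e^{-2(s+t)}\vphi^*g-(dt^2+h)\big\|_{C^{1,1/2}}\le\de\,,
\end{gather}
the norm being that of $dt^2+h$. The chart is {\bf of class $C^6$} if the last bound holds in $C^6$. Given $-\infty<a\le b\le\infty$, we set
\[
I=[a,b]\,,\qquad w(s)=1+\max\big\{0,\min\{s-a,b-s\}\big\}\,,
\]
where an infinite endpoint is always understood to be omitted.

\begin{theorem}[Neck theorem]\label{thm neck}
Given $n\ge4$, $\Lambda\ge1$ and $p>1$, there are positive constants $\beta$ and $C$, and for each $\e>0$ there is $\de>0$, such that the following holds. Assume that $(M,g,\tau)$ has a $\de$-chart with link in $\E_\Lambda$ at every scale $s\in I$, and that
\begin{equation}\label{ricci}
e^{2\tau}\,|\Ric_g|\le\de\,w(\tau)^{-p}\qquad\mbox{on $M$}\,.
\end{equation}
Then there are $(Y,h)\in\E_\Lambda$ and a smooth embedding $X:[a-1,b+1]\times Y\to M$, whose image contains $\{\dist(\tau,I)\le1/2\}$, such that
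\begin{equation}\label{neck conclusion}
|\tau\circ X-t|\le\e\,,\qquad|X^*g-g_h|_{g_h}\le\e\,.
\end{equation}
If $b=\infty$, there is also a smooth solution $h_\infty$ of \eqref{link} on $Y$ with
\begin{equation}\label{neck rate}
|X^*g-g_{h_\infty}|_{g_{h_\infty}}\le C\,w(t)^{-\beta}\,.
\end{equation}
\end{theorem}

\begin{remark}[On the assumptions]
The link in the assumption may vary with $s$, the link in the conclusion does not, and $\de$ is independent of $b-a$. A uniform bound on $\Ric_g$ makes $e^{2\tau}|\Ric_g|$ decay exponentially away from the outer end, which is much more than \eqref{ricci} requires.
\end{remark}

\begin{remark}[Earlier results on necks]
For flat cones, neck theorems go back to Bando \cite{Ban90} and to Anderson and Cheeger \cite{AC91}. In a complete Ricci-flat manifold, the effective uniqueness theorem of \cite{CM14} compares a long annulus with a single smooth cone, and Park \cite{Par19} identifies different scales by diffeomorphisms. For hypersurfaces, statements of this kind are due to Edelen \cite{Ede24} and to Maggi and Novack \cite{MN24}.
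\end{remark}

\begin{remark}[Ingredients of the proof]
As in \cite{CM14}, we apply Simon's method \cite{Sim83} to a functional of Einstein--Hilbert type on the cross-section. Lemma \ref{lemma mono} is a relative of Geroch's monotonicity formula \cite{Ger73,HI01}. In Lemma \ref{lemma seq} we add the tail of the error to the energy, as in \cite{HT01}. We then cut the neck where the corrected energy changes sign and iterate from its two ends, as is done for the area deficit in \cite{MN24}. The absorption of an interpolation loss into the \L ojasiewicz exponent is borrowed from \cite{CM15}.
\end{remark}

\subsection{Organization of the paper}\label{sub org}
Section \ref{sec neck} contains the proof of Theorem \ref{thm neck}. Theorems \ref{thm local} and \ref{thm ends} are deduced from it in sections \ref{sec local} and \ref{sec ends}. The regularization result and the gradient inequality used in section \ref{sec neck} are proved in appendices \ref{app smooth} and \ref{app loj}.

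\section{Necks and inverse mean curvature flow}\label{sec neck}
In this section $(M,g,\tau)$ is as in Theorem \ref{thm neck}, and $q=(1+p)/2\in(1,p)$. Constants $c,C$ depend only on $n,\Lambda,p$ and on their subscripts. Given $\e$, we shall choose small parameters $\zeta$, $\s$ and $\de$, in this order.

\subsection{Regularization and a gradient inequality}
We often use the following consequence of the Gagliardo--Nirenberg inequalities. On a compact manifold, possibly with boundary, ranging in a smoothly precompact family, a tensor $T$ with uniform bounds on each of its derivatives satisfies
\begin{equation}\label{interp}
\|T\|_{C^k}\le C_{k,\gamma}\,\|T\|_{L^2}^\gamma\,,\qquad\forall k\ge0\,,\ \gamma\in(0,1)\,.
\end{equation}

\begin{proposition}[Regularization]\label{prop smooth}
There are constants $C_k$ with the following property. Given $\s\in(0,1)$, if $\de$ is small enough, then $\tilde M=\{\dist(\tau,I)<4+2/\s\}$ carries a smooth metric $\tilde g$ such that, for every $k\ge0$,
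\begin{gather}
\label{smooth1}
|\tilde g-g|_g\le\s\,w(\tau)^{-q}\,,\\
\label{smooth2}
e^{(k+2)\tau}|\nabla^k\Rm_{\tilde g}|_{\tilde g}\le C_k\,,\qquad e^{(k+2)\tau}|\nabla^k\Ric_{\tilde g}|_{\tilde g}\le C_k\,w(\tau)^{-q}\,.
\end{gather}
Moreover, $(\tilde M,\tilde g,\tau)$ has a $\s$-chart of class $C^6$ with link in $\E_\Lambda$ at every scale in $[a-3,b+3]$.
\end{proposition}

\begin{proof}
This is proved in appendix \ref{app smooth}.
\end{proof}

We write $R_h$ for the scalar curvature of $h$, and $T^\circ$ for the trace-free part of $T$.

\begin{proposition}[Gradient inequality]\label{prop loj}
{\bf (i):} The volume takes finitely many values on $\E_\Lambda$.

\noindent{\bf (ii):} There are $\theta\in(0,1/2]$, $k_0$ and $C$, depending on $n$ and $\Lambda$, and for each sequence $\{C_k\}$ there is $\zeta_0>0$, such that the following holds. If $(Y,h_0)\in\E_\Lambda$, and $h$ is a metric on $Y$ with the same volume $V$ as $h_0$, with $|h-h_0|_{h_0}\le\zeta_0$, and with $|\nabla^k\Rm_h|\le C_k$ for all $k$, then
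\begin{equation}\label{loj}
\Big|\int_YR_h\,dv_h-m(m-1)V\Big|^{1-\theta}\le C\,\|\Rico_h\|_{C^{k_0}(h)}\,.
\end{equation}
\end{proposition}

\begin{proof}
This is proved in appendix \ref{app loj}.
\end{proof}

\subsection{Foliating the neck}
We consider hypersurfaces $\Sigma_t=X(t,Y)$ of $(\tilde M,\tilde g)$, with unit normal $\nu$, Weingarten map $W=\nabla\nu$ and mean curvature $H=\tr\,W>0$, which move by
\begin{equation}\label{imcf}
\partial_tX=\frac mH\,\nu\,.
\end{equation}
This equation is unchanged when $\tilde g$ is multiplied by a constant. We define a metric $h_t$, functions $\eta$ and $u$, and a trace-free endomorphism $A$ on $Y$ by
\[
h_t=e^{-2t}X(t,\cdot)^*\tilde g\,,\qquad e^tW=\eta\,{\rm Id}+A\,,\qquad u=1/\eta\,.
\]
The speed in \eqref{imcf} is $e^tu$. Hence, lowering indices with $h_t$,
\begin{equation}\label{gauge}
X^*\tilde g=e^{2t}\,(u^2dt^2+h_t)\,,\qquad\partial_th_t=2\,u\,A\,.
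\end{equation}
In particular, the volume form $dv$ of $h_t$ is independent of $t$.

\begin{proposition}[Existence of the foliation]\label{prop flow}
If $\zeta$ is small, and $\s$ is small in terms of $\zeta$, then there are $(Y,h)\in\E_\Lambda$, of volume $V$, and a smooth embedding $X:[a-2,b+2]\times Y\to\tilde M$ solving \eqref{imcf}, whose image contains $\{\dist(\tau,I)\le1\}$, such that $\Vol(Y,h_t)=V$ and
\begin{gather}
\label{flow1}
|\tau\circ X-t|+|A|+|u-1|+|h_{a-2}-h|\le C\,\zeta\,,\\
\label{flow2}
|\nabla^k\Rm_{h_t}|+|\nabla^k\partial_t^lA|+|\nabla^k\partial_t^lu|\le C_{k,l}\,,\qquad\forall k,l\ge0\,.
\end{gather}
Furthermore, each $h_t$ is within $C\zeta$, in $C^0$, of a metric in $\E_\Lambda$ of volume $V$.
\end{proposition}

\begin{proof}
{\bf Step one:} We solve \eqref{imcf} in one chart, for a time $2T$, where $T=T(n,\Lambda)\ge2$ is fixed in step three. Let $\vphi$ be a $\s$-chart of class $C^6$ at scale $s$ with link $(Y,h)$, and let $\bar g=e^{-2s}\vphi^*\tilde g$. In this proof we call $z$ the first coordinate of a chart, and we set $\alpha=1/2$. If $\bar g=g_h$, then the graphs $\{z=t+f(t,y)\}$ move by \eqref{imcf}, up to tangential motions, exactly when
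\[
1+\partial_tf=\frac{m\,J^2}{m-J\,\Div_h(\nabla f/J)}\,,\qquad J=\sqrt{1+|\nabla f|_h^2}\,.
\]
The function $f=0$ is a solution, and the linearization there is $\partial_tf=\Delta_hf/m$. For general $\bar g$, the right-hand side is a smooth function of $\nabla f$, $\nabla^2f$ and the $1$-jet of $\bar g$ at $(t+f,y)$. It thus defines a $C^2$ map of $(f,\bar g)\in C^{2+\alpha,1+\alpha/2}\times C^6$ into $C^{\alpha,\alpha/2}$. By linear Schauder theory and the implicit function theorem, if $\|f_0\|_{C^{2,\alpha}}\le\zeta$ and $\s\le\zeta$ are small in terms of $T$, there is a solution on $[0,2T]$ with $f(0)=f_0$ and
\begin{equation}\label{ift}
\big\|f-e^{t\Delta_h/m}f_0\big\|_{C^{2+\alpha,1+\alpha/2}}\le C_T\,(\zeta^2+\s)\,.
\end{equation}
The first nonzero eigenvalue of $-\Delta_h$ is at least $m$, by Lichnerowicz's theorem. Therefore, if $\bar f_0$ is the mean of $f_0$,
\begin{equation}\label{contract}
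\|f(T)-\bar f_0\|_{C^{2,\alpha}}\le C_*\,e^{-T}\zeta+C_T\,(\zeta^2+\s)\,,
\end{equation}
with $C_*$ independent of $T$. The constants are uniform on $\E_\Lambda$ by compactness.

\noindent{\bf Step two:} We change chart. Let $\vphi'$ be a $\s$-chart of class $C^6$, with link $(Y',h')$, at the scale $s'=s+T+\bar f_0$. On $\{|z-(s'-s)|\le1\}$, the map $(\vphi')^{-1}\circ\vphi$ is an isometry between metrics which are $C^6$-close to cone metrics. It is therefore bounded in $C^7$, by the transformation law of the Christoffel symbols, and the same holds for its inverse. As $\s\to0$, any limit of such maps is an isometry between annuli in cones which shifts $z$ by $s-s'$. It preserves $\nabla z$, so it has the form $(z,y)\mapsto(z+s-s',\iota(y))$, with $\iota$ an isometry of the links.

This has two consequences when $\s$ is small. First, $Y$ and $Y'$ have the same volume, by Proposition \ref{prop loj}-(i). Second, the hypersurface reached at time $T$ is, in the chart $\vphi'$, the graph of a function $f_0'$ with
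\begin{equation}\label{change}
\|f_0'\|_{C^{2,\alpha}}\le C_{**}\,\|f(T)-\bar f_0\|_{C^{2,\alpha}}+{\rm o}(1)\,,
\end{equation}
where $C_{**}=C_{**}(n,\Lambda)$ and ${\rm o}(1)\to0$ as $\s\to0$.

\noindent{\bf Step three:} We iterate. Choose $T$ with $C_*C_{**}e^{-T}\le1/4$, then $\zeta$ with $C_{**}C_T\zeta\le1/4$, and then $\s$ so small that \eqref{contract} and \eqref{change} give $\|f_0'\|_{C^{2,\alpha}}\le\zeta$. Start from $f_0=0$ at the scale $s_0=a-3$, whose link we call $(Y,h)$. Steps one and two can now be repeated at scales $s_{i+1}=s_i+T+{\rm O}(\zeta)$ for as long as $s_i\le b+3$. Consecutive solutions agree on a time interval of length $T$, by uniqueness. They thus form a single flow, which we parametrize by \eqref{imcf}, starting from the first chart.

All the links used have the same volume $V$. Since area grows like $e^{mt}$, we can shift time so that $\Sigma_t$ has area $Ve^{mt}$. By \eqref{ift}, the leaf reached at local time $t'\in[0,2T]$ in the $i$-th chart has area $Ve^{m(s_i+t')}(1+{\rm O}(\zeta))$, and $\tau=s_i+t'+{\rm O}(\zeta)$ on it. Hence $t=s_i+t'+{\rm O}(\zeta)$, uniformly in $i$. Now \eqref{ift} and \eqref{gauge} give \eqref{flow1} and the last assertion of the statement.

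The map $X$ is a local diffeomorphism because $u>0$. If $\Sigma_{t_1}$ meets $\Sigma_{t_2}$, then $|t_1-t_2|\le C\zeta$ by \eqref{flow1}. Both leaves then belong to one family of strictly increasing graphs, so $t_1=t_2$. Thus $X$ is an embedding. By \eqref{chart1}, each point with $\dist(\tau,I)\le1$ lies between the first and the last graph of some family, hence on a leaf.

Finally, by \eqref{smooth2}, the metric $e^{-2s_i}\tilde g$ has harmonic coordinates of uniform size near the $i$-th family, in which each of its derivatives is uniformly bounded. In these coordinates the flow is locally a graph. This graph is bounded in $C^{2+\alpha,1+\alpha/2}$ and solves a uniformly parabolic equation with uniformly smooth coefficients. Interior Schauder estimates bound all its derivatives for $t'\ge1/2$. These time intervals cover $[a-2,b+2]$, which proves \eqref{flow2}.
\end{proof}

\subsection{An almost monotone quantity}
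Let $\rho$ be the tangential part of the Ricci endomorphism of $\tilde g$, multiplied by $e^{2t}$, and let $\omega=e^t\,\Ric_{\tilde g}(\nu,\cdot)|_{T\Sigma_t}$. By \eqref{smooth2}, \eqref{flow1} and \eqref{flow2},
\begin{equation}\label{errors}
\|\rho\|_{C^k(h_t)}+\|\omega\|_{C^k(h_t)}\le C_k\,w(t)^{-q}\,.
\end{equation}
We define the {\bf energy} $E$ and the {\bf dissipation} $D$ by
\[
E(t)=\int_Y\big(R_{h_t}+|A|^2\big)\,dv-m(m-1)V\,,\qquad D(t)=\int_Y\big(|A|^2+|\nabla\log u|^2\big)\,dv\,.
\]
The energy may have either sign.

\begin{lemma}\label{lemma mono}
Along the flow we have
\begin{gather}
\label{traceless}
u\,\Rico_{h_t}=\partial_tA+(m-1)A+(\nabla^2u)^\circ+u\,\rho^\circ\,,\\
\label{mono}
E'(t)\le-(m-1)\,D(t)+C\,w(t)^{-2q}\,.
\end{gather}
\end{lemma}

\begin{proof}
Under a normal variation with speed $N$, the Riccati and Gauss equations give
\[
\partial_tW=-\nabla_\Sigma^2N+N\big(\Ric_\Sigma-\Ric_{\tilde g}^{\top}-H\,W\big)
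\]
as endomorphisms of $T\Sigma$. In our case $N=e^tu$ and $NH=m$, so $B=e^tW$ satisfies
\[
\partial_tB+(m-1)B=-\nabla^2u+u\,(\Ric_{h_t}-\rho)\,.
\]
The trace-free part of this identity is \eqref{traceless}. The contracted Codazzi equation reads $\Div A=(m-1)\,d\eta+\omega$. Since $\langle du,d\eta\rangle=-|\nabla\log u|^2$, it gives
\[
\int_Y\langle\nabla^2u,A\rangle\,dv=(m-1)\int_Y|\nabla\log u|^2\,dv-\int_Y\langle du,\omega\rangle\,dv\,.
\]
By \eqref{gauge} and the first variation of the total scalar curvature, the derivative of $\int_YR_{h_t}dv$ is $-2\int_Yu\,\langle\Rico_{h_t},A\rangle\,dv$. Inserting \eqref{traceless} and the last identity, we find
\[
E'=-2(m-1)\,D+2\int_Y\big(\langle du,\omega\rangle-u\,\langle\rho,A\rangle\big)\,dv\,.
\]
By \eqref{errors} the last term is at most $C\,w^{-q}\sqrt D$, and \eqref{mono} follows.
\end{proof}

\subsection{Decay away from the two ends}

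\begin{lemma}\label{lemma seq}
Let $\theta\in(0,1/2]$, $q>1$, $K\ge1$, and set $w_j=1+\min\{j,N-j\}$ for $0\le j\le N$. Let $E_0,\dots,E_N\in[-K,K]$ and $d_0,\dots,d_{N-1}\ge0$ satisfy, for $0\le j<N$,
\begin{gather}
\label{seq1}
d_j^2\le K\,\big(E_j-E_{j+1}+K\,w_j^{-2q}\big)\,,\\
\label{seq2}
|E_j|^{2-\theta}+|E_{j+1}|^{2-\theta}\le K\,\big(d_j^2+w_j^{-2q}\big)\,.
\end{gather}
Then there are $\kappa=\kappa(\theta,q)>0$ and $C=C(\theta,q,K)$ such that
\begin{equation}\label{seq3}
\sum_{\{j:\,w_j\ge R\}}d_j^2\le C\,R^{-1-\kappa}\,,\qquad\forall R\ge1\,.
\end{equation}
\end{lemma}

\begin{proof}
Define $c_j$ by $c_{\lfloor N/2\rfloor}=0$ and $c_j-c_{j+1}=2Kw_j^{-2q}$, so that $|c_j|\le Cw_j^{1-2q}$. By \eqref{seq1}, the numbers $F_j=E_j+c_j$ satisfy
\begin{equation}\label{seq4}
F_j-F_{j+1}\ge\big(d_j^2+w_j^{-2q}\big)/K\,.
\end{equation}
Let $\mu=\max\{2-\theta,\,2q/(2q-1)\}$. Since $q>1$, we have $\mu\in(1,2)$. Moreover $|c_j|^\mu+|c_{j+1}|^\mu\le Cw_j^{-2q}$, so \eqref{seq2} and \eqref{seq4} give
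\begin{equation}\label{seq5}
|F_j|^\mu+|F_{j+1}|^\mu\le C\,(F_j-F_{j+1})\,.
\end{equation}
Suppose that $F_j>0$. For $i<j$ we have $F_i>F_{i+1}>0$, and by \eqref{seq5}
\[
F_{i+1}^{1-\mu}-F_i^{1-\mu}\ge(\mu-1)\,F_i^{-\mu}\,(F_i-F_{i+1})\ge c\,.
\]
As $F_0\le C$, we obtain $F_j\le C(1+j)^{-1-\kappa}$, where $1+\kappa=1/(\mu-1)$. If $F_j<0$, the same argument applied to the sequence $-F_{N-i}$ gives $|F_j|\le C(1+N-j)^{-1-\kappa}$. Hence $|F_j|\le Cw_j^{-1-\kappa}$ for all $j$. Summing \eqref{seq4} over the interval $\{j:w_j\ge R\}$ proves \eqref{seq3}.
\end{proof}

\subsection{Proof of the neck theorem}

\begin{proof}[Proof of Theorem \ref{thm neck}]
Let $\tilde g$ and $X$ be given by Propositions \ref{prop smooth} and \ref{prop flow}. The constants in \eqref{flow2} do not depend on $\zeta$. Hence, for $\zeta$ small, \eqref{loj} holds for every $h_t$.

\noindent{\bf Step one:} We estimate the dissipation. Let $N=\lceil b-a\rceil+2$ if $b<\infty$, and let $N$ be arbitrary if $b=\infty$. Set
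\[
t_j=a-1+j\,,\qquad I_j=[t_j,t_{j+1}]\,,\qquad E_j=E(t_j)\,,\qquad d_j^2=\int_{I_j}D\,dt\,.
\]
We have $w\ge c\,w_j$ on $I_j$, so \eqref{mono} implies \eqref{seq1}. By \eqref{gauge} and \eqref{flow2}, we can apply \eqref{interp} to $A$ and to $\nabla\log u$ on $(I_j\times Y,dt^2+h_{t_j})$. This gives, for $t\in I_j$ and $\gamma\in(0,1)$,
\begin{equation}\label{pointwise}
\|A\|_{C^k(h_t)}+\|\partial_tA\|_{C^k(h_t)}+\|\nabla u\|_{C^k(h_t)}\le C_{k,\gamma}\,d_j^\gamma\,.
\end{equation}
By \eqref{traceless}, \eqref{errors} and \eqref{loj}, and since $d_j\le C$ and $2(1-\theta)\ge1$,
\begin{equation}\label{energy bound}
\|\Rico_{h_t}\|_{C^{k_0}(h_t)}+|E(t)|^{1-\theta}\le C_\gamma\,\big(d_j^\gamma+w_j^{-q}\big)\,,\qquad\forall t\in I_j\,.
\end{equation}
If $\gamma\ge(2-2\theta)/(2-\theta)$, raising \eqref{energy bound} to the power $2/\gamma$ gives \eqref{seq2}, because $|E|\le C$. Thus \eqref{seq3} holds.

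We now fix such a $\gamma<1$, so close to $1$ that $\beta_0=\gamma(1+\kappa/2)-1>0$, and we set $\beta=\min\{\beta_0,1\}$. At most $4R$ indices satisfy $R\le w_j<2R$. By H\"older's inequality and \eqref{seq3}, the sum of $d_j^\gamma$ over them is at most
\[
C\,R^{1-\gamma/2}\,R^{-(1+\kappa)\gamma/2}=C\,R^{-\beta_0}\,.
\]
Adding over dyadic blocks,
\begin{equation}\label{summable}
\sum_{\{j:\,w_j\ge R\}}d_j^\gamma\le C\,R^{-\beta}\,,\qquad\forall R\ge1\,.
\end{equation}

\noindent{\bf Step two:} We prove \eqref{neck conclusion}. Recall that $\partial_th_t=2uA$. We use \eqref{flow1} on the intervals with $w_j<R$, and \eqref{pointwise} and \eqref{summable} on the others, to get
\[
\int_{t_0}^{t_N}\sup_Y|\partial_th_t|_{h_t}\,dt\le C\,\zeta\,R+C\,R^{-\beta}\,.
\]
With $R=\zeta^{-1/2}$, the right-hand side is at most $C\zeta^{\beta/2}$, independently of $N$. Together with \eqref{flow1}, this shows that $|h_t-h|_h+|u-1|\le C\zeta^{\beta/2}$ on $[a-1,b+1]$. For $\zeta$ small, \eqref{neck conclusion} follows from \eqref{gauge}, \eqref{smooth1} and \eqref{flow1}.

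\noindent{\bf Step three:} We prove \eqref{neck rate}. Let $b=\infty$. Letting $N\to\infty$ in \eqref{summable} and \eqref{energy bound}, and using \eqref{pointwise}, we obtain for every $k$
\[
\int_t^\infty\|\partial_sh_s\|_{C^k(h_s)}\,ds+\|\nabla u\|_{C^0}+\|\Rico_{h_t}\|_{C^0}+|E(t)|\le C_k\,w(t)^{-\beta}\,.
\]
The bound on the integral implies that $h_t$ converges smoothly to a metric $h_\infty$, by the argument of \cite[Sections 14 and 17]{Ham82}, and that $|h_t-h_\infty|\le Cw^{-\beta}$. The limit has $\Rico_{h_\infty}=0$ and mean scalar curvature $m(m-1)$, so it solves \eqref{link}. Finally, the Gauss equation
\[
R_{h_t}+|A|^2=m(m-1)\,\eta^2+e^{2t}\big(R_{\tilde g}-2\,\Ric_{\tilde g}(\nu,\nu)\big)
\]
shows that $m(m-1)\int_Y(\eta^2-1)\,dv=E(t)+{\rm O}(w^{-q})$. The oscillation of $\eta$ on $Y$ is ${\rm O}(w^{-\beta})$, and therefore $|u-1|\le Cw^{-\beta}$. We conclude by \eqref{gauge} and \eqref{smooth1}.
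\end{proof}

\section{Uniqueness of local tangent cones}\label{sec local}
We use two known facts about a noncollapsed sequence of complete $n$-manifolds $(M_i,g_i,x_i)\to(Z,x)$ with a uniform lower Ricci bound.

\noindent{\bf (a)} Volumes of balls converge to the $\mathcal H^n$-measures of the limit balls. If in addition $\Ric_{g_i}\ge-{\rm o}(1)$, and $\Vol(B_R(x_i))/\Vol(B_1(x_i))\to R^n$ for every $R>1$, then $Z$ is a metric cone with vertex $x$ and connected cross-section \cite{Col97,CC96,CC97}.

\noindent{\bf (b)} There is $\e_0(n)>0$ with the following property. If $|\Ric|\le\e_0$ on $B_2(y)$, and $B_2(y)$ is $\e_0$-close to a Euclidean ball of radius $2$, then the $C^{1,3/4}$-harmonic radius at $y$ is at least $c(n)$. Near such points the convergence is $C^{1,1/2}$. If $|\Ric_{g_i}|\to0$, then the limit is smooth and Ricci-flat there, with $|\Rm|\le C(n)$; see \cite{And90} and \cite[Section 7]{CC97}.

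Theorem \ref{thm local} will follow from a statement about smooth manifolds.

\begin{proposition}\label{prop pinched}
Let $(M_i,g_i,x_i)$ be complete and noncollapsed, with $\sup|\Ric_{g_i}|\to0$, and let them converge to $(C(Y),o)$, where $(Y,h)$ is smooth and closed. Let $r_i\in(0,1)$ be such that $r_i^{-n}\Vol(B_{r_i}(x_i))/\Vol(B_1(x_i))\to1$, and set $\tau_i=\log d(x_i,\cdot)$. Then:

\noindent{\bf (i):} $(M_i,e^{-2s_i}g_i,x_i)\to(C(Y),o)$ for every choice of $s_i\in[\log r_i,0]$;

\noindent{\bf (ii):} for $i$ large there are embeddings $X_i:[\log r_i-1,1]\times Y\to M_i$, whose images contain $\{\log r_i\le\tau_i\le0\}$, with
\[
\sup\big(|\tau_i\circ X_i-t|+|X_i^*g_i-g_h|_{g_h}\big)\to0\,.
\]
\end{proposition}

\begin{proof}
Fix a distance which metrizes the pointed Gromov--Hausdorff convergence of proper length spaces. Let $\mathsf d_i(s)$ be the distance between $(M_i,e^{-2s}g_i,x_i)$ and $(C(Y),o)$. Then $\mathsf d_i$ is continuous and $\mathsf d_i(0)\to0$.

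\noindent{\bf Step one:} We construct charts. By (a) and the Bishop--Gromov inequality, $\varrho^{-n}\Vol(B_\varrho(x_i))$ converges to $\Vol(Y)/n$ uniformly for $\varrho\in[r_i,R]$, for each $R>1$. By (a) again, if $s_i\in[\log r_i,0]$, a subsequence of $(M_i,e^{-2s_i}g_i,x_i)$ converges to a cone $C(Y')$ with the same density as $C(Y)$.

As $Y$ is smooth, balls of a small fixed radius centered on the unit sphere of $C(Y)$ are, after rescaling, $(\e_0/4)$-close to Euclidean balls. Hence there is $\kappa_0>0$ such that, if $\mathsf d_i(s_i)\le\kappa_0$, the same holds in $C(Y')$ with $\e_0/2$. By dilation invariance, (b) then applies at all points of $C(Y')\setminus\{o\}$. Thus $C(Y')\setminus\{o\}$ is smooth and Ricci-flat, and the convergence is $C^{1,1/2}$ there. The dilations are smooth by the Myers--Steenrod theorem, and hence so is the distance from $o$, which is the length of their generator. It follows that $Y'\in\E_\Lambda$ for some $\Lambda=\Lambda(Y)$, and that, along the subsequence, there are ${\rm o}(1)$-charts at scale $s_i$ with link $Y'$.

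\noindent{\bf Step two:} We apply the neck theorem. Let $a_i\in[\log r_i,0]$ be such that $\mathsf d_i\le\kappa_0$ on $[a_i,0]$. By step one, arguing by contradiction, there are $\de_i\to0$ such that $\de_i$-charts with links in $\E_\Lambda$ exist at all scales in $[a_i,0]$. If $\de_i\to0$ slowly enough, then \eqref{ricci} holds with $p=2$ on $\{-\infty<\tau_i<2/\de_i\}$. Theorem \ref{thm neck} provides $(Y_i,h_i)\in\E_\Lambda$ and embeddings $X_i$ of $[a_i-1,1]\times Y_i$ which satisfy \eqref{neck conclusion} with $\e_i\to0$.

We claim that, whenever $s_i\in[a_i,0]$ and $\vphi_i$ are ${\rm o}(1)$-charts at scale $s_i$ with a fixed link $Y'$,
\begin{equation}\label{same link}
(Y_i,h_i)\to Y'\qquad\mbox{in the Gromov--Hausdorff sense}\,.
\end{equation}
Indeed, $G_i(t,y)=\vphi_i^{-1}(X_i(s_i+t,y))$ embeds $[-1,1]\times Y_i$ into $\R\times Y'$. It changes the product metrics and the coordinate $t$ by ${\rm o}(1)$, and its image contains $[-1/4,1/4]\times Y'$. Restrict $G_i$ and $G_i^{-1}$ to $\{t=0\}$ and project onto the links. The resulting maps $Y_i\to Y'$ and $Y'\to Y_i$ are $(1+{\rm o}(1))$-Lipschitz, and their compositions move points by ${\rm o}(1)$. This proves \eqref{same link}. Taking $s_i=0$, we see that $Y_i\to Y$.

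\noindent{\bf Step three:} We conclude. If (i) fails, there is $\kappa_1\in(0,\kappa_0]$ such that, along a subsequence, $\mathsf d_i$ takes the value $\kappa_1$ in $[\log r_i,0]$. Let $a_i$ be the largest point where it does. Along a further subsequence, the rescalings at $a_i$ converge to a cone $C(Y')$ at distance $\kappa_1$ from $C(Y)$. By step one and \eqref{same link} with $s_i=a_i$, we have $Y_i\to Y'$. So $Y'$ is isometric to $Y$, a contradiction.

Hence (i) holds, and step two applies with $a_i=\log r_i$. By the compactness of $\E_\Lambda$, the convergence $Y_i\to Y$ is smooth up to diffeomorphisms. Composing $X_i$ with these diffeomorphisms gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm local}]
Let $\varrho_k\to0^+$ be such that $(Z,d/\varrho_k,x)\to(C(Y),o)$.

\noindent{\bf Step one:} We prove (i) and (iii). Let $r_k\in(0,\varrho_k)$ be arbitrary. By (a), if $i_k\to\infty$ fast enough, then the volume ratios of $M_{i_k}$ at the radii $r_k$ and $\varrho_k$ both tend to $\Theta$. Proposition \ref{prop pinched} then applies to $(M_{i_k},\varrho_k^{-2}g_{i_k},x_{i_k})$, with inner radii $r_k/\varrho_k$. By its first conclusion, $(Z,d/r_k,x)\to(C(Y),o)$. Every sequence of radii tending to zero has a subsequence with $r_k<\varrho_k$, so (i) follows.

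For (iii), let $R_k\to\infty$. Take $i_k\to\infty$ fast enough, and set $r_k=R_k\lambda_{i_k}<\varrho_k$. The volume ratio of $M_{i_k}$ at radius $r_k$ again tends to $\Theta$, now by the assumption on $Z'$. The same argument shows that $Z'$, rescaled by $1/R_k$, converges to $C(Y)$.

\noindent{\bf Step two:} We prove (ii). Let $\e>0$ be small. There is $\varrho=\varrho_k$ such that, for every $r\in(0,\varrho)$ and for infinitely many $i$, there is an embedding
\[
X:[\log r-1,\log\varrho+1]\times Y\to M_i
\]
which covers $\{r\le d(x_i,\cdot)\le\varrho\}$ and satisfies \eqref{neck conclusion} with $\tau=\log d(x_i,\cdot)$. Otherwise we could choose $r_k$ and $i_k$ as in step one so as to contradict Proposition \ref{prop pinched}-(ii).

Regard $X$ as a map on an annulus in $C(Y)$, and let $y,y'\in B_{\varrho/8}(o)\setminus B_{4r}(o)$. Then
\begin{equation}\label{distances}
\big|d_{g_i}(X(y),X(y'))-d_{C(Y)}(y,y')\big|\le C\,\e\,d_{C(Y)}(y,y')+C\,r\,.
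\end{equation}
To see this, take a minimizing path in either space. It stays in the ball of radius $\varrho$. If it enters the ball of radius $2r$, remove the portion between its first and last visits. Transfer what remains by $X$ or $X^{-1}$, and join the two loose ends through the center, at a cost of at most $Cr$.

Let $i\to\infty$ and then $r\to0^+$ in \eqref{distances}. The Arzel\`a--Ascoli theorem gives a $(1+C\e)$-bi-Lipschitz embedding of $B_{\varrho/8}(o)$ into $Z$. It takes $o$ to $x$, and its image contains $B_{\varrho/16}(x)$.
\end{proof}

\section{The structure of ends}\label{sec ends}

\begin{proof}[Proof of Theorem \ref{thm ends}]
{\bf Step one:} We show that, if $p>1$, all blowdowns are cones. We have $\Ric\ge-m\,k(r)$ on $M$, with $k(r)=C(2+r)^{-2}\log(2+r)^{-p}$. Let $\psi''=k\psi$, $\psi(0)=0$, $\psi'(0)=1$. Since $\int_0^\infty r\,k\,dr<\infty$, the function $\psi'$ increases to a finite limit. The Laplacian and volume comparison theorems, and \eqref{quadratic}, give
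\begin{equation}\label{comparison}
\Delta r\le\frac{m\,\psi'}{\psi}=\frac{m+{\rm o}(1)}r\,,\qquad\lim_{R\to\infty}\frac{\Vol(\{r<R\})}{R^n}=v_\infty\in(0,\infty)\,,
\end{equation}
the first in the sense of distributions.

Let $R_j\to\infty$, and consider $R_j^{-2}g$ and $r_j=r/R_j$. On each set $\{1/L<r_j<L\}$, the curvature and the volume are bounded above, and by \cite{CGT82} the injectivity radius is bounded below. A subsequence therefore converges locally in $C^{1,1/2}$, away from the base point, to a possibly disconnected manifold $(M_\infty,g_\infty)$. The limit is Ricci-flat by \eqref{logdecay}, hence smooth in harmonic coordinates. The functions $r_j$ converge locally uniformly to a proper function $\varrho:M_\infty\to(0,\infty)$.

The $\Delta r_j$ are locally bounded above, so they are locally bounded as measures. An integration by parts shows that $r_j\to\varrho$ in $W^{1,2}_{\rm loc}$, and thus $|\nabla\varrho|=1$ almost everywhere. By \eqref{comparison}, $\mu=m/\varrho-\Delta\varrho$ is a nonnegative measure, and $\varrho$ pushes the volume measure forward to $n\,v_\infty\,\varrho^md\varrho$. For $\chi\in C_c^\infty(0,\infty)$ we find
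\[
\int_{M_\infty}\chi(\varrho)\,d\mu=n\,v_\infty\int_0^\infty\Big(\frac{m\,\chi}\varrho+\chi'\Big)\,\varrho^m\,d\varrho=0\,.
\]
Hence $\mu=0$, so that $\Delta(\varrho^2/2)=n$ and $\varrho$ is smooth. Bochner's formula gives $|\nabla^2(\varrho^2/2)|^2=n$, and therefore $\nabla^2(\varrho^2/2)=g_\infty$. Thus $M_\infty$ is the cone, without its vertex, over the compact manifold $\{\varrho=1\}$. The components of this manifold belong to $\E_\Lambda$ for some $\Lambda=\Lambda(n,K)$.

\noindent{\bf Step two:} We prove (i). Set $\tau=\log r$ and $p'=(1+p)/2$, and let $\de\le1/10$ be given by Theorem \ref{thm neck} for $\Lambda$, $p'$ and $\e=1/10$. By step one there is $s_0$ such that, for $s\ge s_0$, the set $\{|\tau-s|\le\de^{-1}-1\}$ is covered by finitely many pairwise disjoint embeddings which satisfy \eqref{chart2} and have links in $\E_\Lambda$.

If $\vphi$ is one of them and $|s-s'|\le1$, $s'\ge s_0$, then the connected set $\vphi([-4,4]\times Y)$ lies in the image of exactly one embedding at scale $s'$. This puts the embeddings at the two scales in bijection. Consequently $\{\tau>s_0\}$ is a disjoint union of finitely many open sets $U_1,\dots,U_\ell$, and each $(U_i,g,\tau)$ has a $\de$-chart at every scale $s\ge s_0+2/\de$.

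For $a$ large, \eqref{logdecay} gives $e^{2\tau}|\Ric|\le K\tau^{-p}\le\de\,w(\tau)^{-p'}$ on $\{\tau>a/2\}$, where $I=[a,\infty)$. We apply Theorem \ref{thm neck} to each $U_i\cap\{\tau>a/2\}$. With $\varrho=e^t$, \eqref{neck rate} is the required estimate. As in the proof of \eqref{distances}, it follows that every blowdown of $M$ consists of the cones over the components of $Y$, joined at their vertices.

\noindent{\bf Step three:} We prove (ii). For each $m\ge4$ there is a smooth family $\{h_\lambda\}_{\lambda\in[-1,1]}$ of solutions of \eqref{link}, on a closed connected manifold $Y$, such that $h_{-1}$ and $h_1$ are not isometric.

For $m=4$, take Tian's K\"ahler--Einstein metrics \cite{Tia90} along a path of smooth cubic surfaces whose endpoints are neither biholomorphic nor conjugate. They vary smoothly by the implicit function theorem, as there are no holomorphic vector fields. They have holonomy ${\rm U}(2)$, so each determines its complex structure up to sign. For $m=5$, take the Sasaki--Einstein circle bundles over these surfaces \cite[Chapter 11]{BG08}. Their cones have holonomy ${\rm SU}(3)$, so each metric determines its Reeb field up to sign, and hence the base. For $m\ge6$, take suitably scaled products of the four-dimensional examples with a round sphere.

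On each of the two ends of $M=\R\times Y$, use the metric
\[
g=e^{2t}\big(dt^2+h_{\lambda(t)}\big)\,,\qquad\lambda(t)=\sin(\log t)\,,\qquad t\ge2\,,
\]
and extend it smoothly in between. Then $r=e^t+{\rm O}(1)$, and \eqref{quadratic} holds. Since $g$ is Ricci-flat when $\lambda$ is constant,
\[
e^{2t}\,|\Ric_g|\le C\,\big(|\lambda'|+|\lambda''|\big)\le C/t\,,
\]
which is \eqref{logdecay} with $p=1$. As $\lambda'\to0$, for every $\lambda\in[-1,1]$ the union of two copies of $C(Y,h_\lambda)$, joined at the vertex, is a tangent cone at infinity.
\end{proof}

\appendix

\section{Regularization of a neck}\label{app smooth}
Mollification at a fixed relative scale would change even a Ricci-flat metric, while we need a change proportional to the Ricci curvature. We obtain it by applying the next lemma twice, to the metric and to the transition maps.

\begin{lemma}\label{lemma almost}
Let $Pv=a^{ij}(x,v)\,\partial_{ij}v+b(x,v,\partial v)$ act on maps $v:B_1\subset\R^n\to\R^N$. Let $v$ be smooth, with $\|v\|_{C^1}\le C_0$ and $|Pv|\le\xi$. Assume that, on a fixed neighborhood of the range of $(x,v,\partial v)$, the $a^{ij}$ are scalar and uniformly elliptic, and each derivative of $a$ and $b$ is bounded. If $\xi$ is small, then there is a smooth $v'$ on $B_{1/2}$ with
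\[
\|v-v'\|_{W^{2,2n}(B_{1/2})}\le C\,\xi\,,\qquad\|v'\|_{C^k(B_{1/2})}\le C_k\quad\forall k\,.
\]
All constants depend only on the stated bounds.
\end{lemma}

\begin{proof}
Interior estimates bound $v$ in $W^{2,2n}(B_{3/4})$. On a ball $B\subset B_{3/4}$ of small radius $\ell$, consider $z\in W^{2,2n}\cap W_0^{1,2n}(B)$, with norm $\|z\|=\|\partial^2z\|_{L^{2n}}$. Then $\|z\|_{C^1}\le C\ell^{1/2}\|z\|$. Omitting $x$ from the notation, the equation $P(v+z)=0$ is
\begin{align*}
a^{ij}(v)\,\partial_{ij}z=-Pv&-\big[a^{ij}(v+z)-a^{ij}(v)\big]\,\partial_{ij}(v+z)\\
&-\big[b(v+z,\partial v+\partial z)-b(v,\partial v)\big]\,.
\end{align*}
The operator on the left has an inverse bounded independently of small $\ell$. On $\{\|z\|\le1\}$, the right-hand side is Lipschitz into $L^{2n}$ with constant $C\ell^{1/2}$. For a fixed small $\ell$, the contraction principle gives a solution with $\|z\|\le C\xi$. Since $v+z$ is bounded in $C^{1,1/2}$ and solves $P(v+z)=0$, Schauder estimates bound each of its derivatives on the concentric ball of radius $\ell/2$. We patch these local solutions with a fixed partition of unity.
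\end{proof}

By using local coordinates, the lemma applies on compact subsets of manifolds, to tensors and to maps. For maps, one patches in a Euclidean space containing the target and projects back.

\begin{proof}[Proof of Proposition \ref{prop smooth}]
By translating the given charts, we have $2\de$-charts $\vphi_j$, with links $(Y_j,h_j)\in\E_\Lambda$, at all the scales $s_j=10j$, $j\in\mathbb Z$, with $\dist(s_j,I)\le1/(2\de)$. Set $\xi_j=\de\,w(s_j)^{-p}$, and note that $\xi_j$ and $\xi_{j+1}$ are comparable. On $Q_j=[-9,9]\times Y_j$, the metric $\bar g_j=e^{-2s_j}\vphi_j^*g$ satisfies
\[
\|\bar g_j-g_{h_j}\|_{C^{1,1/2}}\le C\,\de\,,\qquad|\Ric_{\bar g_j}|\le C\,\xi_j\,.
\]
Below, {\it uniformly smooth} means bounded in each $C^k$, independently of $j$ and $\de$.

\noindent{\bf Step one:} We regularize each $\bar g_j$. We first look for a harmonic map from $(Q_j,\bar g_j)$ to $(\R\times Y_j,g_{h_j})$ which is the identity on $\partial Q_j$. When $\bar g_j=g_{h_j}$ the identity is a solution. As $g_{h_j}$ is Ricci-flat, the linearized operator there is $-\nabla^*\nabla$, which is invertible under Dirichlet conditions. The implicit function theorem gives a solution $\Phi_j$ with $\|\Phi_j-{\rm id}\|_{C^{2,1/2}}\le C\de$, which is a smooth diffeomorphism of $Q_j$.

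We replace $\vphi_j$ by $\vphi_j\circ\Phi_j^{-1}$. The bounds above persist, and the identity is now harmonic from $\bar g_j$ to $g_{h_j}$. In this gauge, DeTurck's formula \cite{DeT83} reads
\[
-2\,\Ric_{\bar g_j}=\bar g_j^{\,kl}\,\nabla_k\nabla_l\,\bar g_j+b(x,\bar g_j,\nabla\bar g_j)\,,
\]
where $\nabla$ is the connection of $g_{h_j}$ and $b$ is uniformly smooth. Lemma \ref{lemma almost} gives uniformly smooth metrics $g_j'$ on $[-8,8]\times Y_j$ with $\|g_j'-\bar g_j\|_{W^{2,2n}}\le C\xi_j$. In particular $\|\Ric_{g_j'}\|_{L^{2n}}\le C\xi_j$. By Sobolev's inequality and \eqref{interp},
\begin{equation}\label{local metric}
\|g_j'-\bar g_j\|_{C^1}\le C\,\xi_j\,,\qquad\|\Ric_{g_j'}\|_{C^k}\le C_k\,\xi_j^{q/p}\,.
\end{equation}

\noindent{\bf Step two:} We regularize the transition maps. The map $\psi_j=\vphi_{j+1}^{-1}\circ\vphi_j$ is defined on $[3,7]\times Y_j$, and its first component is $t-10+{\rm O}(\de)$. It is an isometry from $\bar g_j$ to $e^{20}\bar g_{j+1}$, so its second covariant derivative vanishes. Hence $\psi_j$ and $\psi_j^{-1}$ are bounded in $C^2$. By \eqref{local metric}, the tension field of $\psi_j$ with respect to $g_j'$ and $g_{j+1}'$ is ${\rm O}(\xi_j)$.

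We apply Lemma \ref{lemma almost} to the harmonic map equation of these two metrics. It gives uniformly smooth maps $\psi_j'$ on $[3.2,6.8]\times Y_j$ with $\|\psi_j'-\psi_j\|_{C^1}\le C\xi_j$. For small $\de$ they are embeddings with uniformly smooth inverses. The tensor $e^{20}(\psi_j')^*g_{j+1}'-g_j'$ is uniformly smooth, and it is ${\rm O}(\xi_j)$ in $C^0$. By \eqref{interp},
\begin{equation}\label{mismatch}
\big\|e^{20}(\psi_j')^*g_{j+1}'-g_j'\big\|_{C^k([4,6]\times Y_j)}\le C_k\,\xi_j^{q/p}\,.
\end{equation}

\noindent{\bf Step three:} We patch. The map $\psi_j^{-1}\circ\psi_j'$ is within $C\xi_j$ of the identity in $C^1$. Using a cut-off function and the exponential map, we find an embedding $\vartheta_j$ of $[-7,6]\times Y_j$ into $Q_j$ with
\[
\vartheta_j={\rm id}\ \mbox{ for $t\le3.5$}\,,\qquad\vartheta_j=\psi_j^{-1}\circ\psi_j'\ \mbox{ for $t\ge4$}\,,\qquad\|\vartheta_j-{\rm id}\|_{C^1}\le C\,\xi_j\,.
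\]
Consider the charts $\tilde\vphi_j=\vphi_j\circ\vartheta_j$, restricted to $(-5.5,5.5)\times Y_j$. Only consecutive ones overlap, and they do so inside $\tilde\vphi_j(\{t>4\})$. There $\tilde\vphi_j=\tilde\vphi_{j+1}\circ\psi_j'$, so all transition maps are uniformly smooth.

Fix $\chi\in C_c^\infty((-5.5,5.5);[0,1])$ with $\chi=1$ on $[-5.2,5.2]$. Normalizing the functions $\chi(t)\circ\tilde\vphi_j^{-1}$, we obtain a partition of unity $\{\chi_j\}$ on $\{\dist(\tau,I)<1/(4\de)\}$, which is uniformly smooth in these charts. We define
\[
\tilde g=\sum_j\chi_j\,e^{2s_j}\,(\tilde\vphi_j)_*\,g_j'\,.
\]
Each metric in this sum differs from $g$ by ${\rm O}(\xi_j)$, which gives \eqref{smooth1} for small $\de$. By \eqref{mismatch}, $e^{-2s_j}\tilde\vphi_j^*\tilde g-g_j'$ is ${\rm O}(\xi_j^{q/p})$ in each $C^k$. Since $\xi_j^{q/p}\le w(s_j)^{-q}$, \eqref{smooth2} follows from \eqref{local metric}.

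\noindent{\bf Step four:} We construct the charts of class $C^6$. Suppose that they fail to exist at scales $s^{(i)}$, for a sequence of necks with $\de_i\to0$. Let $\vphi^{(i)}$ be $2\de_i$-charts for $g_i$ at these scales. We may assume that their links converge smoothly to some $(Y,h)\in\E_\Lambda$. By \eqref{chart2} and step three, the pull-backs of $e^{-2s^{(i)}}\tilde g_i$ under $\vphi^{(i)}$ converge locally uniformly to $g_h$, and those of $\tau_i-s^{(i)}$ converge to $t$.

These metrics also have uniformly smooth atlases on bounded ranges of $t$, so a subsequence converges in the smooth Cheeger--Gromov sense. The limit is isometric to $(\R\times Y,g_h)$ as a length space, hence smoothly, by the Myers--Steenrod theorem. After this identification, the embeddings which realize the smooth convergence, composed with $(\vphi^{(i)})^{-1}$, converge locally uniformly to the identity. For $i$ large they are $\s$-charts of class $C^6$, a contradiction.
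\end{proof}

\section{The gradient inequality}\label{app loj}
An inequality of this type is proved in \cite{CM14} for a weighted functional. We derive the version needed here from the following abstract form of Simon's theorem \cite[Theorem 2]{FM20}.

{\it Let $\mathcal X\subset\tilde{\mathcal X}\subset\mathcal X^*$ be continuous embeddings of Banach spaces, with $\langle x,x\rangle\ne0$ for $x\in\mathcal X\setminus\{0\}$. Let $F$ be a $C^2$ function near $0\in\mathcal X$, whose differential is represented by a real analytic map $\mathcal M$ with values in $\tilde{\mathcal X}$. If $\mathcal M(0)=0$ and $\mathcal M'(0):\mathcal X\to\tilde{\mathcal X}$ is Fredholm of index zero, then $|F(x)-F(0)|^{1-\theta}\le C\,\|\mathcal M(x)\|_{\tilde{\mathcal X}}$ near $0$, for some $\theta\in(0,1/2]$.}

\begin{proof}[Proof of Proposition \ref{prop loj}]
Fix $(Y,h_0)\in\E_\Lambda$ and an integer $s>m/2+4$, and set
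\[
\F(h)=\int_Y\big(R_h-(m-1)(m-2)\big)\,dv_h\,,\qquad Z(h)=\Ric_h-(m-1)\,h\,.
\]
The $L^2(h)$-gradient of $\F$ is $-G$, where $G=\mathcal BZ=Z-\frac12(\tr_hZ)\,h$. The map $\mathcal B$ is invertible because $m\ge3$.

\noindent{\bf Step one:} We prove that, for $h$ close to $h_0$ in $C^{s+3}$,
\begin{equation}\label{loj EH}
|\F(h)-\F(h_0)|^{1-\theta}\le C\,\|Z(h)\|_{C^{s-2}(h)}\,.
\end{equation}
Let $\mathcal X$ and $\tilde{\mathcal X}$ be the spaces of $h_0$-divergence-free symmetric $2$-tensors of class $H^s$ and $H^{s-2}$, paired by $L^2(h_0)$. Let $F(k)=\F(h_0+k)$. Its gradient $\mathcal M(k)$ is obtained from $Z(h_0+k)$ by a pointwise linear map depending analytically on $k$, followed by the orthogonal projection onto $\tilde{\mathcal X}$. Hence $\mathcal M$ is analytic, and $\|\mathcal M(k)\|_{H^{s-2}}\le C\|Z(h_0+k)\|_{H^{s-2}}$.

The operator $L=G'(h_0)$ is formally self-adjoint and annihilates Lie derivatives of $h_0$. So it takes values in divergence-free tensors, and $\mathcal M'(0)=-L|_{\mathcal X}$. The self-adjoint operator $L+\Div^*\Div$ preserves the splitting $\ker\Div\oplus{\rm Im}\,\Div^*$, and equals $L$ on the first summand.

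This operator is elliptic. Indeed, its symbol at $\xi\ne0$ preserves the space of symmetric products $\xi\odot v$, where it equals the symbol of $\Div^*\Div$ and is injective. On the orthogonal complement $\{k:k(\xi,\cdot)=0\}$ the symbol is
\[
k\mapsto\tfrac12\,\mathcal B\big(|\xi|^2k+(\tr\,k)\,\xi\otimes\xi\big)\,,
\]
which is also injective. Thus $\mathcal M'(0)$ is Fredholm of index zero, and the abstract inequality applies to $F$.

A general $h$ is reduced to this case as in Ebin's slice theorem \cite{Ebi70}. For a vector field $v$, let $\phi_v(y)=\exp_y(v(y))$. The map $(v,h)\mapsto\Div_{h_0}(\phi_v^*h)$ is $C^1$ from a neighborhood of $(0,h_0)$ in $H^{s+1}\times C^{s+3}$ into the $H^{s-1}$ forms orthogonal to the Killing fields. Its derivative in $v$ at $(0,h_0)$ is onto. By the implicit function theorem, $\phi_v^*h-h_0$ is a small element of $\mathcal X$ for some small $v$. Since $\F(\phi_v^*h)=\F(h)$ and $Z(\phi_v^*h)=\phi_v^*Z(h)$, we obtain \eqref{loj EH}.

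\noindent{\bf Step two:} We conclude. Let $\bar R$ be the mean of $R_h$, and let $\lambda=\bar R/(m(m-1))$. Then
\[
\F(\lambda h)=2(m-1)\,\lambda^{m/2}\,\Vol(Y,h)\,,\qquad Z(\lambda h)=\Rico_h+\frac{R_h-\bar R}m\,h\,.
\]
The Bianchi identity $(m-2)\,dR_h=2m\,\Div\,\Rico_h$ bounds $R_h-\bar R$ by $\Rico_h$ in $C^{s-2}$. Applying \eqref{loj EH} to $\lambda h$, we get
\[
\big|\lambda^{m/2}\,\Vol(Y,h)-\Vol(Y,h_0)\big|^{1-\theta}\le C\,\|\Rico_h\|_{C^{s-2}(h)}\,.
\]
If $h$ solves \eqref{link}, this says that the two volumes agree. The volume is therefore locally constant on the compact class $\E_\Lambda$, which proves (i).

If instead the two volumes are assumed equal, we obtain \eqref{loj} in a $C^{s+3}$-neighborhood of $h_0$, with $k_0=s-2$. Up to diffeomorphisms, finitely many such neighborhoods cover $\E_\Lambda$, and we take the smallest $\theta$ and the largest $C$. By Cheeger--Gromov compactness, if $\zeta_0$ is small, every metric as in (ii) lies in one of these neighborhoods up to a diffeomorphism. This proves (ii).
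\end{proof}

\begin{thebibliography}{BKN89}

\bibitem[AC91]{AC91} M.~T. Anderson and J.~Cheeger. Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded. {\em Geom. Funct. Anal.}, 1:231--252, 1991.

\bibitem[And90]{And90} M.~T. Anderson. Convergence and rigidity of manifolds under Ricci curvature bounds. {\em Invent. Math.}, 102:429--445, 1990.

\bibitem[Ban90]{Ban90} S.~Bando. Bubbling out of Einstein manifolds. {\em Tohoku Math. J.}, 42:205--216, 1990.

\bibitem[BG08]{BG08} C.~P. Boyer and K.~Galicki. {\em Sasakian geometry}. Oxford University Press, 2008.

\bibitem[BKN89]{BKN89} S.~Bando, A.~Kasue, and H.~Nakajima. On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth. {\em Invent. Math.}, 97:313--349, 1989.

\bibitem[CC96]{CC96} J.~Cheeger and T.~H. Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. {\em Ann. of Math.}, 144:189--237, 1996.

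\bibitem[CC97]{CC97} J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below. I. {\em J. Differential Geom.}, 46:406--480, 1997.

\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov, and M.~Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. {\em J. Differential Geom.}, 17:15--53, 1982.

\bibitem[CM14]{CM14} T.~H. Colding and W.~P. Minicozzi II. On uniqueness of tangent cones for Einstein manifolds. {\em Invent. Math.}, 196:515--588, 2014.

\bibitem[CM15]{CM15} T.~H. Colding and W.~P. Minicozzi II. Uniqueness of blowups and \L ojasiewicz inequalities. {\em Ann. of Math.}, 182:221--285, 2015.

\bibitem[CN13]{CN13} T.~H. Colding and A.~Naber. Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications. {\em Geom. Funct. Anal.}, 23:134--148, 2013.

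\bibitem[CN15]{CN15} J.~Cheeger and A.~Naber. Regularity of Einstein manifolds and the codimension 4 conjecture. {\em Ann. of Math.}, 182:1093--1165, 2015.

\bibitem[Col97]{Col97} T.~H. Colding. Ricci curvature and volume convergence. {\em Ann. of Math.}, 145:477--501, 1997.

\bibitem[CT94]{CT94} J.~Cheeger and G.~Tian. On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay. {\em Invent. Math.}, 118:493--571, 1994.

\bibitem[DeT83]{DeT83} D.~M. DeTurck. Deforming metrics in the direction of their Ricci tensors. {\em J. Differential Geom.}, 18:157--162, 1983.

\bibitem[DS17]{DS17} S.~Donaldson and S.~Sun. Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II. {\em J. Differential Geom.}, 107:327--371, 2017.

\bibitem[Ebi70]{Ebi70} D.~G. Ebin. The manifold of Riemannian metrics. In {\em Global Analysis}, Proc. Sympos. Pure Math. 15, pages 11--40. Amer. Math. Soc., 1970.

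\bibitem[Ede24]{Ede24} N.~Edelen. Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index. {\em Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem[FM20]{FM20} P.~M.~N. Feehan and M.~Maridakis. \L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces. {\em J. Reine Angew. Math.}, 765:35--67, 2020.

\bibitem[Ger73]{Ger73} R.~Geroch. Energy extraction. {\em Ann. New York Acad. Sci.}, 224:108--117, 1973.

\bibitem[Ham82]{Ham82} R.~S. Hamilton. Three-manifolds with positive Ricci curvature. {\em J. Differential Geom.}, 17:255--306, 1982.

\bibitem[HI01]{HI01} G.~Huisken and T.~Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. {\em J. Differential Geom.}, 59:353--437, 2001.

\bibitem[HO25]{HO25} Y.~Huang and T.~Ozuch. Regularity of Einstein 5-manifolds via 4-dimensional gap theorems. arXiv:2512.21317, 2025.

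\bibitem[Hol26]{Kah26} Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds. Preprint, arXiv:2612.26793, 2026.

\bibitem[HT01]{HT01} S.-Z. Huang and P.~Tak\'a\v c. Convergence in gradient-like systems which are asymptotically autonomous and analytic. {\em Nonlinear Anal.}, 46:675--698, 2001.

\bibitem[JN21]{JN21} W.~Jiang and A.~Naber. $L^2$ curvature bounds on manifolds with bounded Ricci curvature. {\em Ann. of Math.}, 193:107--222, 2021.

\bibitem[KS22]{KS22} K.~Kr\"oncke and \'A.~Szab\'o. Optimal coordinates for Ricci-flat conifolds. arXiv:2203.01711, 2022.

\bibitem[MN24]{MN24} F.~Maggi and M.~Novack. Isoperimetric residues and a mesoscale flatness criterion for hypersurfaces with bounded mean curvature. {\em Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem[Par19]{Par19} J.~Park. Canonical identification at infinity for Ricci-flat manifolds. arXiv:1910.12287, 2019.

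\bibitem[Per97]{Per97} G.~Perelman. A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone. In {\em Comparison Geometry}, MSRI Publ. 30, pages 165--166. Cambridge University Press, 1997.

\bibitem[Sim83]{Sim83} L.~Simon. Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems. {\em Ann. of Math.}, 118:525--571, 1983.

\bibitem[Tia90]{Tia90} G.~Tian. On Calabi's conjecture for complex surfaces with positive first Chern class. {\em Invent. Math.}, 101:101--172, 1990.

\end{thebibliography}
\end{document}
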